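\documentclass{article}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{propo}{Proposition}[section]

\newcommand{\G}{\Gamma}
\newcommand{\g}{\gamma}
\newcommand{\e}{\varepsilon}
\newcommand{\Sub}{\operatorname{Sub}}
\newcommand{\Stab}{\operatorname{Stab}}
\newcommand{\Sch}{\operatorname{Sch}}
\newcommand{\wh}{\widehat}

\title{On uniformly recurrent subgroups and binary subshifts\footnote{AMS Subject Classification: 37B05, 37B10, 37A15, 20E99}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that every uniformly recurrent subgroup $Z$ of a countable group $\G$ is the set of stabilizers of a minimal subshift of $\{0,1\}^\G$. The stabilizer map of this subshift is continuous, and it induces a bijection between the invariant probability measures of the subshift and those of $Z$. In particular, every countable group has a free, minimal, uniquely ergodic binary subshift. We also realize every closed invariant set of subgroups by a subshift on three symbols, and show that three is optimal.
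\end{abstract}

\textbf{Keywords.} uniformly recurrent subgroups, subshifts, invariant random subgroups, unique ergodicity

\section{Introduction}
A countable group $\G$ acts by conjugation on the compact space $\Sub(\G)$ of its subgroups. The minimal closed invariant subsets are the {\it uniformly recurrent subgroups} (URS) of Glasner and Weiss \cite{GW1}. Let $Z\subset\Sub(\G)$ be any nonempty closed invariant set. We call a continuous action of $\G$ on a zero-dimensional compact metric space $X$ a {\it $Z$-proper system} if the stabilizer map $x\mapsto\G_x=\Stab(x)$ is continuous and has image $Z$. In that case $Z$ is the stability system of $X$ in the sense of \cite{GW1}. All our measures are Borel probability measures. A {\it lift} of an invariant measure $\theta$ on $Z$ is an invariant measure on $X$ that the stabilizer map sends to $\theta$. A {\it subshift} is a closed invariant subset of $A^\G$, where $A$ is finite and $(\g x)(\delta)=x(\delta\g)$.

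Glasner and Weiss asked whether each URS is the stability system of a minimal action. Elek \cite{E1} showed this for finitely generated groups. His system consists of Schreier graphs together with vertex colorings, and the number of colors depends on the number of generators. Matte Bon and Tsankov \cite{MT} settled the question for all locally compact groups, and realized every closed invariant $Z$ with a continuous stabilizer map. For countable groups their spaces are quotients of Stone--\v{C}ech compactifications, and no finite alphabet is obtained. Elek \cite{E2,E3} later constructed $Z$-proper systems carrying invariant measures. Our main result is that two symbols always suffice, with no record kept of the Schreier graph, and that the system can be given exactly the same invariant measures as $Z$.

\begin{theorem}\label{t1}
Let $Z$ be a URS of a countable group $\G$. Then there is a minimal $Z$-proper subshift $X\subset\{0,1\}^\G$ such that every invariant measure on $Z$ has exactly one lift to $X$.
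\end{theorem}

The trivial URS gives the following.

\begin{corollary}\label{cor}
Every countable group $\G$ has a free, minimal, uniquely ergodic subshift in $\{0,1\}^\G$.
\end{corollary}

Free binary subshifts over all countable groups are due to Gao, Jackson and Seward \cite{GJS1,GJS2}; see also \cite{ABT,BF}. Free subshifts with an invariant measure were found in \cite{E1} for finitely generated sofic groups, and they exist in general by work of Seward and Tucker-Drob \cite{ST} and Bernshteyn \cite{B1}. The survey \cite{GW2} asks whether such a subshift can be minimal, and Elek \cite{E3}, building on Weiss \cite{W2}, obtained free minimal Cantor actions with invariant measures. Minimal uniquely ergodic systems are familiar for amenable groups \cite{W1} and for residually finite groups \cite{CP}. We know of no earlier construction of a free, minimal, uniquely ergodic action of an arbitrary countable group, even on the Cantor set.

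The next two results treat sets $Z$ that need not be minimal.

\begin{theorem}\label{t2}
Let $Z\subset\Sub(\G)$ be nonempty, closed and invariant, and suppose that no subgroup of finite index is an accumulation point of $Z$. Then there is a $Z$-proper subshift of $\{0,1\}^\G$ to which every invariant measure on $Z$ has exactly one lift.
\end{theorem}

The hypothesis always holds when $\G$ is finitely generated. Such a group therefore has a single binary subshift whose invariant measures correspond bijectively to all its invariant random subgroups \cite{AGV}.

\begin{theorem}\label{t3}
For every countable group $\G$ and every nonempty closed invariant $Z\subset\Sub(\G)$ there is a $Z$-proper subshift of $\{0,1,2\}^\G$ to which every invariant measure on $Z$ lifts. For $\G=\bigoplus_{\mathbb N}\mathbb Z/2\mathbb Z$ this statement fails with two symbols, and it fails for every finite alphabet if the lifts are required to be unique.
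\end{theorem}

The same construction works for Borel actions. The first assertion below was proved for free actions by Seward and Tucker-Drob, who left the aperiodic case open \cite[Section 3.3]{ST}. For related results on measure preserving actions, see \cite{S}.

\begin{theorem}\label{t4}
Every Borel action of $\G$ on a standard Borel space with all orbits infinite admits an equivariant Borel map to $\{0,1\}^\G$ that preserves stabilizers. If finite orbits are allowed, there is such a map to $\{0,1,2\}^\G$.
\end{theorem}

We follow the general plan of \cite{GJS2,ST}: make a sparse set of markers recognizable, and write different labels around nearby markers. The counting argument of \cite{ST} needs freeness. We replace it by the observation that the Voronoi cell of a marker can be listed without repetitions from the marker set alone, with no knowledge of the stabilizer (Lemma \ref{cells}). Uniqueness of lifts comes from a continuous version of the Ab\'ert--Weiss theorem that holds for all invariant measures at once (Lemma \ref{random}). Invariant measures of a nonamenable group need not lift along factor maps, so the data used in that lemma must also be stored in the subshift. We do not treat nondiscrete groups.

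\section{Colored Schreier graphs and cells}
Fix a nonempty closed invariant set $Z\subset\Sub(\G)$. For a finite set $A$, the space of $A$-colored rooted Schreier graphs over $Z$ is
$$\Sch_A(Z)=\{(H,x)\in Z\times A^\G: hx=x\text{ for all }h\in H\}.$$
Here $x$ is just a coloring of $\G/H$. The space is compact, $\G$ acts on it diagonally, and $\pi$ denotes the projection to $Z$. A closed invariant set $X\subset\Sch_A(Z)$ is {\it proper} if $\pi(X)=Z$ and $\Stab(x)=H$ for all $(H,x)\in X$. Then $(H,x)\mapsto x$ is injective on $X$, so it identifies $X$ with a $Z$-proper subshift of $A^\G$. Our task is to construct proper sets.

Let $Y$ be a $Z$-proper system. The {\it name} of $y\in Y$ under a function $f:Y\to A$ is $f[y]\in A^\G$, where $f[y](\g)=f(\g y)$. We put
$$\wh f(y)=(\G_y,f[y])\in\Sch_A(Z).$$
The map $\wh f$ is equivariant, and it is continuous if $f$ is. We say that one quantity {\it determines} another if the second is a function of the first. When both are continuous maps on a compact space, this function is continuous.

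A {\it window} is a finite symmetric subset of $\G$ containing $1$. The sets $\{y:\g y=\delta y\}$ are clopen. So if all orbits are infinite, compactness gives for each $N$ a window $R$ with $|Ry|>N$ for all $y$. Likewise, if $M$ is clopen and $\G M=Y$, there is a window $T$ with $TM=Y$. For such a $T$ and any finite $R$,
\begin{equation}\label{many}
|TRy\cap M|\geq |Ry|/|T|\qquad(y\in Y).
\end{equation}

A simple graph on a clopen set $M\subset Y$ is {\it local} if for some window $F$ the neighbors of every $y$ lie in $Fy$, and for each $\g$ the set of $y$ adjacent to $\g y$ is clopen. An example is the {\it $S$-graph} on $M$, for a window $S$, which joins distinct $y,y'\in M$ when $y'\in Sy$. Its independent sets are called {\it $S$-sparse}. The following is the standard clopen form of the greedy arguments of \cite{KST}; compare \cite{B2}.

\begin{lemma}\label{greedy}
The vertex set of a local graph is a finite disjoint union of clopen independent sets, and there is a clopen maximal independent set. Any continuous proper coloring of a clopen subset by positive integers extends to a continuous proper coloring in which each newly colored vertex $y$ has color at most $\deg(y)+1$.
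\end{lemma}
\begin{proof}
Each vertex has a clopen neighborhood $U$ such that every $\g\in F$ either fixes $U$ pointwise or satisfies $\g U\cap U=\emptyset$. Such a $U$ is independent, and compactness gives the partition. Now treat its pieces in turn. For the second claim, select the vertices of the piece that have no selected neighbor. For the third, give each uncolored vertex of the piece the least color not used by a neighbor.
\end{proof}

Given a clopen set $M$, a window $S$ and an integer $r\geq1$, choose a clopen set $P\subset M$ that is maximal subject to its points having pairwise distances greater than $2r$ in the $S$-graph on $M$. Order the words over $S$ by length and then lexicographically. The {\it address} of $y\in M$ is the first word $w=(q_1,\dots,q_l)$ such that $q_i\cdots q_1y\in M$ for all $i$ and $\bar wy\in P$, where $\bar w=q_l\cdots q_1$. The {\it center} of $y$ is $\bar wy$, and a {\it cell} consists of all points with a given center. Addresses are locally constant and have length at most $2r$. Distinct points of a cell have distinct addresses, so each cell is ordered by address, with its center first.

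\begin{lemma}\label{cells}
A cell with at most $r$ points is a whole component of the $S$-graph on $M$. For $y\in M$, the names $1_M[y]$ and $1_P[y]$ determine the address of $y$ and a list $\g_1,\dots,\g_N$ such that $\g_1y,\dots,\g_Ny$ is the cell of $y$, in order and without repetitions.
\end{lemma}
\begin{proof}
A cell contains the ball of radius $r$ about its center. This ball is a component or has more than $r$ points, which proves the first claim. By definition, the two names determine the address of every point $\g y\in M$. If $w_0$ is the address of $y$, the center of $y$ is $z=\bar w_0y$. The cell of $z$ has a point with address $w$ if and only if $\bar w^{-1}z$ lies in $M$ and has address $w$. List the elements $\bar w^{-1}\bar w_0$ for these words $w$.
\end{proof}

We will work over a space of proper colorings, similar to those used in \cite{E3,B2}. Fix windows $F_1\subset F_2\subset\cdots$ with union $\G$. Let $Y_Z$ be the compact space of sequences $(H,x_1,x_2,\dots)$, where $H\in Z$ and $x_n:\G/H\to\{1,\dots,4|F_n|\}$ gives different colors to $\delta H$ and $f\delta H$ whenever $f\in F_n$ and these cosets differ. Such colorings exist for every $H$, and the stabilizer of $(H,x_1,x_2,\dots)$ is $H$. Thus $Y_Z$ is $Z$-proper.

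A {\it morphism} of $Z$-proper systems is a continuous equivariant map that preserves stabilizers. It maps each orbit bijectively onto an orbit. The morphisms $V\to Y_Z$ are exactly the maps
$$v\mapsto(\G_v,c_1[v],c_2[v],\dots),$$
where $c_n$ is a continuous proper coloring of the $F_n$-graph on $V$ with colors $1,\dots,4|F_n|$.

\begin{lemma}\label{lift}
Every invariant measure $\theta$ on $Z$ has a lift to $Y_Z$.
\end{lemma}
\begin{proof}
Given $H$, construct each $x_n$ in rounds. In every round each vertex of $\G/H$ proposes a uniformly random color, all proposals being independent. An uncolored vertex accepts its proposal unless a neighbor already has that color or proposes it in the same round. It accepts with probability at least $1/2$, so it remains uncolored after $j$ rounds with probability at most $2^{-j}$. We obtain measures $\lambda_H$ on the fibers of $Y_Z$, and $H\mapsto\lambda_H$ is Borel and equivariant. Then $\int\lambda_H\,d\theta(H)$ is a lift.
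\end{proof}

\section{Codes}
Let $Y=Y_Z$. A {\it register} is a pair $(M,k)$, where $M\subset Y$ is clopen and $k\geq2$. A {\it filling} of it is an arbitrary function $s:Y\to\{0,\dots,k-1,*\}$ with $s^{-1}(*)=Y\setminus M$. The pairs $(y,s[y])$, over all points and fillings, form a compact space $\Omega(M,k)$. Indeed, they are the pairs $(y,x)$ such that $\G_y$ fixes $x$ and $x(\g)=*$ exactly when $\g y\notin M$.

A {\it code} from $(P,l)$ to $(M,k)$ is a map $E$ from fillings of the first register to fillings of the second with two properties.
\begin{itemize}
\item {\it Locality.} There are a window $W$ and a continuous function $\Psi$ on $Y\times\{0,\dots,l-1,*\}^W$ with $(Es)(y)=\Psi(y,s[y]|_W)$.
\item {\it Decodability.} If $(Es)[y]=(Es')[y']$, then $s(y)=s'(y')$.
\end{itemize}
By translation, $(Es)[y]$ determines all of $s[y]$. Note that the decoder is given neither $y$ nor $\G_y$. The code is {\it full} if $\G P=Y$, and {\it monotone} if $s\leq s'$ on $P$ implies $Es\leq Es'$ on $M$. Let
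$$X(E)=\{\wh{Es}(y): y\in Y,\ s\text{ a filling of }(P,l)\}.$$
This invariant set of colored Schreier graphs is compact, being a continuous image of $\Omega(P,l)$. We say that $E$ {\it separates} $g\in\G$ on $L\subset Y$ if $(Es)[gy]\neq(Es)[y]$ for all $s$ and all $y\in L$ with $gy\neq y$. A composition $EE'$ of codes is a code, and $X(EE')\subset X(E)$. If $E$ or $E'$ separates $g$ on $L$, then so does $EE'$.

\begin{lemma}\label{separate}
Let $M\subset Y$ be clopen, $L\subset\G M$ compact, $g\in\G$ and $k=3$. There is a monotone code from a register $(P,k)$ to $(M,3)$ that separates $g$ on $L$, with $\G P=\G M$. If all orbits are infinite and $\G M=Y$, the same holds for every $k\geq3$.
\end{lemma}
\begin{proof}
Choose a window $T$ with $L\subset TM$, and put $F=\{tg^{\pm1}t^{-1}:t\in T\}$. Choose $r\geq k$ such that $2^{N-k}>|F|N+1$ for all $N>r$. Let $S\supset F$ be a window. If $k>3$, use (\ref{many}) to take $S$ so large that $|Sy\cap M|>r$ for all $y$. Form the cells of $(M,S,r)$, with set of centers $P$. Cells with at most $r$ points can occur only if $k=3$.

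Join two distinct centers if some element of $F$ sends a point of one cell into the other. In this local graph, the center of a cell with $N$ points has degree at most $|F|N$. Lemma \ref{greedy} gives a continuous proper coloring $\ell$ of $P$ with $\ell(z)\leq|F|N+1$.

Given a filling $s$ of $(P,k)$, define $Es$ by writing a word along each cell. Let the cell have $N$ points and center $z$, and let $i=s(z)$.
\begin{itemize}
\item If $N>r$, write $2$, then $\ell(z)$ as a binary number with $N-k$ digits, then $i$ ones and $k-1-i$ zeros.
\item If $2\leq N\leq r$, write $10$, $20$ or $21$ for $i=0,1,2$ respectively, followed by $N-2$ zeros.
\item If $N=1$, write $i$.
\end{itemize}
This map is local and monotone. A cell with at most $r$ points is a whole component. Hence in all cases the centers are precisely the points that carry the largest symbol occurring in their component. So $(Es)[y]$ determines $1_M[y]$ and $1_P[y]$. By Lemma \ref{cells}, for $y\in M$ it determines the address of $y$ and the word written on the cell of $y$. This word determines $s(z)$, and also $\ell(z)$ if $N>r$. Thus $E$ is a code.

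Suppose that $y\in L$, $gy\neq y$ and $(Es)[gy]=(Es)[y]$. Take $t\in T$ with $v=ty\in M$, and let $v'=tgy$. The distinct points $v,v'$ have the same name. So $v'\in M$, their addresses agree, and consequently their cells differ. Since $v'\in Fv$, these cells lie in one component, so both have more than $r$ points. Their centers are joined, so their labels $\ell$ differ. But the labels are determined by the common name, a contradiction.
\end{proof}

\begin{lemma}\label{binary}
For windows $S,R$ let
$$O_{S,R}=\{y\in Y:|Sy|\geq2,\ |Ry|>|S|^2+|S|\}.$$
There is a monotone code from a register $(P,3)$ to $(Y,2)$ with $\G P=\G O_{S,R}$. In particular, if all orbits are infinite, there is a full such code.
\end{lemma}
\begin{proof}
Put $Q=SR$ and let $P$ be a clopen maximal $Q^{-1}Q$-sparse subset of $O_{S,R}$. The sets $Qz$, $z\in P$, are disjoint. Using a fixed order on $R$, let $a_0,\dots,a_{|S|}$ be the first $|S|+1$ distinct points of $Rz\setminus S^2z$. Set
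$$B_0(z)=\emptyset,\qquad B_1(z)=Sa_0,\qquad B_2(z)=Sa_0\cup\dots\cup Sa_{|S|}.$$
These sets lie in $Qz\setminus Sz$. Let $Es$ be the indicator function of $P\cup\bigcup_{z\in P}B_{s(z)}(z)$. This map is local and monotone.

A point of $B_{s(z)}(z)$ belongs to a set $Sa$ on which $Es$ is identically $1$. A point $z\in P$ does not. Indeed, $z$ is the only point of $Sz$ with symbol $1$, so we would have $a=z$, contradicting $|Sz|\geq2$. Thus $(Es)[y]$ determines $1_P[y]$. For $z\in P$ and $q,q'\in Q$, sparseness shows that $qz=q'z$ if and only if $q^{-1}q'z\in P$. So the name of $z$ determines the number of points of $Qz$ with symbol $1$. This determines $s(z)$, because $0<|B_1(z)|\leq|S|<|B_2(z)|$.
\end{proof}

\begin{lemma}\label{limit}
Let $E_1,E_2,\dots$ be full codes into the same register, with $X(E_1)\supset X(E_2)\supset\cdots$. Suppose that each $g\in\G$ is separated on $Y$ by some $E_n$. Then $X=\bigcap_nX(E_n)$ is proper, and every invariant measure on $Z$ has a lift to $X$.
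\end{lemma}
\begin{proof}
Compactness gives $\pi(X)=Z$, and separation gives $\Stab(x)=H$ for $(H,x)\in X$. If $s$ is the filling that is $0$ on its register, then $\wh{E_ns}:Y\to X(E_n)$ is continuous and equivariant. Push forward the lift of Lemma \ref{lift} by these maps and take a weak limit point.
\end{proof}

\section{Colorings and invariant measures}
In this section all subgroups in $Z$ have infinite index. Ab\'ert and Weiss \cite{AW} showed that a free measure preserving action has colorings whose local statistics are almost those of independent colors, and Tucker-Drob \cite{TD} extended this to nonfree actions. We need one continuous coloring that serves all invariant measures, and we find it by the method of conditional expectations.

For a locally constant $G:\Sch_A(Z)\to\mathbb R^d$, let $\bar G(H)$ be the mean of $G(H,x)$ when the vertices of $\G/H$ are colored independently and uniformly. The function $\bar G$ is locally constant.

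\begin{lemma}\label{random}
Let $V$ be a $Z$-proper system, $G$ as above and $\e>0$. There is a continuous $a:V\to A$ such that every invariant measure $\nu$ on $V$ satisfies
$$\Big\|\int G(\wh a(v))\,d\nu-\int\bar G(\G_v)\,d\nu\Big\|_\infty<\e.$$
\end{lemma}
\begin{proof}
Choose a window $W$ such that $G(H,x)$ depends only on $H$ and $x|_W$. Partition $V$ into clopen $W^2$-sparse sets $C_1,\dots,C_m$. Each set $Wv$ contains at most one point of each $C_j$. We define $a$ on these sets in turn. Once it is defined on $C_1\cup\dots\cup C_j$, let $G_j(v)$ be the mean of $G(\wh a(v))$ when the remaining points of $Wv$ are colored independently and uniformly. Then $G_j$ is locally constant, $G_0(v)=\bar G(\G_v)$ and $G_m=G\circ\wh a$.

Consider step $j$. For $z\in C_j$, $v\in Wz$ and $i\in A$, let $G_{j-1}(v\,|\,i)$ be the mean defining $G_{j-1}(v)$, conditioned on $a(z)=i$. Put
$$\Delta(z,i)=\sum_{v\in Wz}\big(G_{j-1}(v\,|\,i)-G_{j-1}(v)\big).$$
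Then $\sum_{i\in A}\Delta(z,i)=0$. Call the function $\Delta(z,\cdot)$ the {\it type} of $z$. It is locally constant in $z$, so there are finitely many types.

Given $r$, take a window $S$ with $|Sv|>r$ for all $v$ and form the cells of $(V,S,r)$, with set of centers $P$. Every cell has more than $r$ points. In each cell and for each type, go through the points of $C_j$ of that type in order, assigning the letters of $A$ cyclically. This defines $a$ continuously on $C_j$. Complete cycles contribute zero to the sum of $\Delta(z,a(z))$ over the points of $C_j$ in a cell. Hence the norm of that sum is at most a constant $b$ that does not depend on $r$.

Let $\nu$ be invariant. We apply the mass transport principle twice, first moving from $v$ to the point of $C_j\cap Wv$, if there is one, and then from that point to its center:
$$\Big\|\int(G_j-G_{j-1})\,d\nu\Big\|_\infty=\Big\|\int_{C_j}\Delta(z,a(z))\,d\nu\Big\|_\infty\leq b\,\nu(P)\leq\frac br.$$
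Choose $r>bm/\e$, and sum over $j$.
\end{proof}

\begin{propo}\label{equi}
Let $V$ be a $Z$-proper system, $h:Y\to\{0,1\}$ continuous and $\e>0$. There are a morphism $\psi:V\to Y$ and a continuous $u:Z\to\mathbb R$ such that every invariant measure $\nu$ on $V$ satisfies
$$\Big|\int h(\psi v)\,d\nu-\int u(\G_v)\,d\nu\Big|<\e.$$
\end{propo}
\begin{proof}
Choose $m$ and a window $W$ such that $h(H,x_1,x_2,\dots)$ depends only on $H\cap W$ and $x_1|_W,\dots,x_m|_W$. Take $j$ with $m|W|2^{-j}<\e/3$. Consider the first $j$ rounds of the procedure of Lemma \ref{lift} for the first $m$ colorings, and let $A$ be the finite set of possible lists of proposals of one vertex.

A point of $\Sch_A(Z)$ yields $m$ partial proper colorings. If one of them is undefined at some $wH$ with $w\in W$, put $G'=1$ and $G''=0$. Otherwise put $G'=0$, and let $G''$ be the common value of $h$ at the points of $Y$ that extend these partial colorings. Both functions are locally constant, and $\overline{G'}<\e/3$.

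Apply Lemma \ref{random} to $(G',G'')$ and $\e/3$. Using the resulting $a$ as the proposals, we get continuous proper colorings of clopen subsets of $V$. Complete them, and choose the colorings of index greater than $m$, by Lemma \ref{greedy}. The corresponding morphism satisfies $|h\circ\psi-G''\circ\wh a|\leq G'\circ\wh a$. So $u=\overline{G''}$ has the required property.
\end{proof}

\section{The proof of Theorem \ref{t1}}
If a URS contains a subgroup $H$ of finite index, it is the conjugacy class of $H$. The finite orbit of $1_H\in\{0,1\}^\G$ then proves the theorem. So we continue to assume that all subgroups in $Z$ have infinite index. We assume that $Z$ is minimal only where this is stated.

A {\it $k$-code} is a full code from some register $(P,k)$ to $(Y,2)$. We say that $E'$ {\it refines} $E$ if $X(E')\subset X(E)$. The first lemma makes most patterns independent of the filling.

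\begin{lemma}\label{thin}
Let $E$ be a $3$-code, $W$ a window, $\e>0$ and $k\geq3$. There are a $k$-code $E'$ refining $E$, a continuous map $p:Y\to\{0,1\}^W\cup\{\bot\}$ and a closed set $B\subset X(E')$ such that:
\begin{enumerate}
\item[(a)] if $p(y)\neq\bot$, then $(E's)[y]|_W=p(y)$ for all $s$;
\item[(b)] if $p(y)=\bot$, then $\wh{E's}(y)\in B$ for all $s$;
\item[(c)] $\nu(B)<\e$ for every invariant measure $\nu$ on $X(E')$.
\end{enumerate}
\end{lemma}
\begin{proof}
By Lemma \ref{separate}, $E$ is refined by a full code $E_1$ from a register $(M,k+1)$. Choose a window $U$ such that $(E_1s)[y]|_W$ depends only on $y$ and $s[y]|_U$. Choose $N>|U|/\e$, a window $R$ with $|Ry|\geq N$ for all $y$, and a clopen maximal $R^2$-sparse subset $P$ of $M$. Then $\G P=Y$. To define $E'$, take a filling of $(P,k)$, put the symbol $k$ on $M\setminus P$, and apply $E_1$. Set $p=\bot$ on $UP$. Elsewhere $(E's)[y]|_W$ does not depend on $s$, and we let $p(y)$ be this pattern.

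Let $K=\{\wh{E's}(y):y\in P,\ s\text{ a filling}\}$ and $B=UK$. Then (a) and (b) hold, and for (c) it suffices to show that $\nu(K)\leq1/N$. By decodability, $\wh{E's}(y)\in K$ only if $y\in P$. Order $R$, and for $q\in R$ let $K_q$ consist of the $(H,x)\in K$ with $qH\neq q'H$ for all $q'<q$. The sets $qK_q$ are disjoint. Indeed, suppose that $\xi=\wh{E's}(y)\in K_q$ and $q\xi\in q'K$ with $q'<q$. Then $y$ and $q'^{-1}qy$ both lie in $P$, so $qy=q'y$, contradicting $\xi\in K_q$. Each point of $K$ lies in at least $N$ of the sets $K_q$. Hence $N\nu(K)\leq\sum_q\nu(qK_q)\leq1$.
\end{proof}

Codes can be pulled back along a morphism $\varphi:Y\to Y$. If $E$ is a $k$-code from $(P,k)$ with local rule $\Psi$, define $E^\varphi$ on fillings of $(\varphi^{-1}P,k)$ by the rule $\Psi(\varphi y,\cdot)$. Since $\varphi$ is bijective on each orbit, for any $y$ and $s$ there is a filling $s'$ of $(P,k)$ with $s'[\varphi y]=s[y]$. Then
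\begin{equation}\label{pull}
\wh{E^\varphi s}(y)=\wh{Es'}(\varphi y).
\end{equation}
It follows that $E^\varphi$ is a $k$-code refining $E$.

The next lemma stores sparse data in a register. It is important that $S$ depends on $T$ and not on $M$, since we will apply it to a pullback that is chosen after the data.

\begin{lemma}\label{store}
For every window $T$ there is a window $S$ with the following property. Let $M$ be clopen with $TM=Y$, let $D$ be clopen and $S$-sparse, and let $d$ be a continuous filling of $(D,3)$. Then there is a continuous filling $\sigma$ of $(M,3)$ such that $\wh\sigma(y)$ determines $\wh d(y)$.
\end{lemma}
\begin{proof}
By (\ref{many}) there is a window $R$ with $|Ry\cap M|>3|T|$ for all $y$ and all such $M$. Put $S=TR^2T$, so that the sets $RTv$, $v\in D$, are disjoint. Fix orders on $T$ and $R$, and number the elements of $T\times\{0,1,2\}$ by $1,\dots,3|T|$.

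For $v\in D$ take the first $t\in T$ with $z=tv\in M$, and let $j$ be the number of $(t,d(v))$. Put $\sigma(z)=2$, and put $\sigma=1$ on the first $j$ other points of $Rz\cap M$. On the rest of $M$ let $\sigma=0$. Then $d(y)=i$ if and only if, for some $t\in T$, we have $\sigma(ty)=2$ and the number of points of $Rty$ with symbol $1$ is the number of $(t,i)$. This condition depends only on $\G_y$ and $\sigma[y]$. Apply it to all translates of $y$.
\end{proof}

\begin{propo}\label{unique}
Let $E$ be a $3$-code, $W$ a window, $C\subset\{0,1\}^W$ and $\e>0$. There are a $3$-code $E''$ refining $E$ and a continuous $u:Z\to\mathbb R$ such that every invariant measure $\nu$ on $X(E'')$ satisfies
$$\Big|\nu\{(H,x):x|_W\in C\}-\int u\circ\pi\,d\nu\Big|<2\e.$$
\end{propo}
\begin{proof}
Apply Lemma \ref{thin} with $k=9$. We obtain $p$, $B$ and a code $E'$ from a register $(P,9)$. Let $h$ be the indicator function of $p^{-1}(C)$. For some $m$, it depends only on the subgroup and the first $m$ colorings. Choose a window $T$ with $TP=Y$, let $S$ be given by Lemma \ref{store}, and let $D$ be a clopen maximal $S$-sparse subset of $Y$.

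Starting from $(D,3)$, apply Lemma \ref{separate} with $L=Y$ to the elements of $\G$ in turn, and compose. The resulting full codes into $(D,3)$ give sets $V_1\supset V_2\supset\cdots$ in $\Sch_{\{0,1,2,*\}}(Z)$. By Lemma \ref{limit}, their intersection $V$ is a $Z$-proper system. Apply Proposition \ref{equi} to $V$, $h$ and $\e$ to get $\psi$ and $u$.

We now pass from $V$ to one of the $V_n$. Let $c_1,\dots,c_m$ be the first $m$ colorings that define $\psi$, extended to continuous functions on $V_1$ with the same sets of colors. The condition
$$c_i(f\xi)\neq c_i(\xi)\quad\text{for all }i\leq m\text{ and }f\in F_i\setminus\pi(\xi)$$
is clopen in $\xi$ and holds on $V$. So it holds on $V_n$ for large $n$, and there
$$h'(\xi)=h(\pi(\xi),c_1[\xi],\dots,c_m[\xi])$$
is a well-defined continuous extension of $h\circ\psi$. Moreover, for large $n$,
\begin{equation}\label{finite}
\Big|\int(h'-u\circ\pi)\,d\mu\Big|<\e\quad\text{for every invariant measure $\mu$ on }V_n.
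\end{equation}
Otherwise a weak limit of counterexamples would be an invariant measure on $V$ contradicting the choice of $\psi$ and $u$. Fix such an $n$. Applying the $n$th code to the zero filling gives a continuous filling $d$ of $(D,3)$ with $\wh d(Y)\subset V_n$.

Let $\varphi:Y\to Y$ be the morphism whose first $m$ colorings are $c_i\circ\wh d$ and which leaves the other colorings unchanged. Then $h\circ\varphi=h'\circ\wh d$. The set $M=\varphi^{-1}P$ satisfies $TM=Y$, so Lemma \ref{store} provides a filling $\sigma$ of $(M,3)$ that stores $d$. For a filling $s$ of $(M,3)$ put
$$E''s=(E')^\varphi(3\sigma+s),$$
where the sum is taken on $M$. This is a $3$-code refining $E'$. The point $\xi=\wh{E''s}(y)$ determines $\wh\sigma(y)$, and hence $\wh d(y)$. As $\Omega(M,3)$ is compact, we get a continuous equivariant map
$$\lambda:X(E'')\to V_n,\qquad\lambda(\xi)=\wh d(y).$$
If $\xi=(H,x)\notin B$, then (\ref{pull}) and Lemma \ref{thin} give $x|_W=p(\varphi y)$, so
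$$1_C(x|_W)=h(\varphi y)=h'(\lambda\xi).$$
The claim follows from $\nu(B)<\e$ and from (\ref{finite}) for $\mu=\lambda_*\nu$.
\end{proof}

For minimality we paste patterns into the base system, an idea used by Weiss \cite{W2} and Elek \cite{E3} for free actions.

\begin{lemma}\label{paste}
Let $Z$ be a URS and $p$ a continuous map from $Y$ to a finite set. There is a morphism $\varphi:Y\to Y$ such that each value of $p\circ\varphi$ is attained on every orbit.
\end{lemma}
\begin{proof}
First let $O\subset Y$ be open and nonempty. We find a morphism $\psi:Y\to Y$ such that $\psi^{-1}O$ meets every orbit. Take $(H_0,b_1,b_2,\dots)\in O$. Choose $m$ and a window $W$ such that, with $S=WF_mW$, the set $O$ contains every $(H,x_1,x_2,\dots)$ with $H\cap S=H_0\cap S$ and $x_n|_W=b_n|_W$ for $n\leq m$. Let $D$ be a clopen maximal $S$-sparse subset of $\{y:\G_y\cap S=H_0\cap S\}$. It meets every orbit because $Z$ is minimal.

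Put $c_n(wz)=b_n(w)$ for $z\in D$, $w\in W$ and $n\leq m$. For $f\in F_m$, $w,w'\in W$ and $z,z'\in D$, we have $fwz=w'z'$ if and only if $z=z'$ and $fwH_0=w'H_0$. So $c_n$ is a well-defined continuous proper coloring of the $F_n$-graph on $WD$. By Lemma \ref{greedy} these colorings extend to a morphism $\psi$, and $\psi(D)\subset O$.

Now start with $\varphi=\mathrm{id}$ and go through the values $t$ of $p$. If $O=(p\circ\varphi)^{-1}(t)$ is nonempty, replace $\varphi$ by $\varphi\circ\psi$. Morphisms map orbits onto orbits. Hence a value attained on every orbit keeps this property at later steps, and a value that is not attained never reappears.
\end{proof}

\begin{propo}\label{minimal}
Let $Z$ be a URS, $E$ a $3$-code, $W$ a window and $\e>0$. There are a $3$-code $E''$ refining $E$ and a set $C\subset\{0,1\}^W$ such that each pattern in $C$ occurs on every orbit of $X(E'')$, and $\nu\{(H,x):x|_W\in C\}>1-\e$ for every invariant measure $\nu$ on $X(E'')$.
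\end{propo}
\begin{proof}
Apply Lemma \ref{thin} with $k=3$, and then Lemma \ref{paste} to $p$. Let $E''=(E')^\varphi$, and let $C$ consist of the values of $p\circ\varphi$ other than $\bot$. Both claims follow from (\ref{pull}) and (a)--(c).
\end{proof}

We can now prove Theorem \ref{t1}. Start with the $3$-code of Lemma \ref{binary} and form successive refinements $E_1,E_2,\dots$, carrying out each of the following countably many tasks.
\begin{itemize}
\item For each $g\in\G$, compose with a code from Lemma \ref{separate} that separates $g$ on $Y$.
\item For each $W$, $C$ and rational $\e>0$, apply Proposition \ref{unique}.
\item If $Z$ is a URS, apply Proposition \ref{minimal} for each $W$ and rational $\e>0$.
\end{itemize}
By Lemma \ref{limit}, $X=\bigcap_nX(E_n)$ is proper and every invariant measure on $Z$ lifts to it. We identify $X$ with a subshift of $\{0,1\}^\G$. By the second task, two lifts of the same measure agree on all cylinder sets, so they are equal.

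Suppose that $Z$ is a URS, and let $X_0$ be a minimal subset of $X$. Then $\pi(X_0)=Z$, so $X_0$ is $Z$-proper. Let $\nu$ be an invariant measure on $X$. By the third task, for every window $W$ and $\nu$-almost every $x$, the pattern $x|_W$ occurs in $X_0$. Since $X_0$ is closed, $\nu(X_0)=1$. Thus every invariant measure on $Z$ has exactly one lift to $X_0$. This proves Theorem \ref{t1} and Corollary \ref{cor}. \qed

\section{Finite orbits and Borel actions}
\begin{proof}[Proof of Theorem \ref{t2}]
Let $Z_\infty$ be the set of subgroups of infinite index in $Z$. The other points of $Z$ are isolated, so they are countable in number and $Z_\infty$ is closed. If $Z_\infty$ is empty, then $Z$ is finite and the orbits of the functions $1_H$, one for each conjugacy class, suffice. Otherwise the previous section gives a proper set $X_\infty=\bigcap_nX(E_n)$ over $Z_\infty$ with unique lifts. Here the $E_n$ are $3$-codes over $Y_\infty=Y_{Z_\infty}\subset Y=Y_Z$.

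Call an orbit in $\Sch_{\{0,1\}}(Z)$ {\it exact} if its points $(H,x)$ satisfy $\Stab(x)=H$. We claim that every open neighborhood $O$ of $X_\infty$ contains an exact orbit over all but finitely many of the conjugacy classes in $Z\setminus Z_\infty$.

Choose $E=E_n$ with $X(E)\subset O$, and let $(M,3)$ be its source register. Extend $M$ to a clopen set $\tilde M\subset Y$, and extend the local rule of $E$ continuously over $Y$, with values in $\{0,1\}$. This defines $\tilde Es$ for every filling $s$ of $(\tilde M,3)$. By decodability and compactness, there is a continuous $\Theta:\{0,1\}^\G\to\{0,1,2,*\}$ with $\Theta((Es)[y])=s(y)$ over $Y_\infty$. The conditions
$$y\in\G\tilde M,\qquad\Theta((\tilde Es)[y])=s(y),\qquad(\G_y,(\tilde Es)[y])\in O$$
define an open subset of $\Omega(\tilde M,3)$ that contains all pairs with $y\in Y_\infty$. The image of its complement in $Z$ is a compact set of isolated points, so it is finite. Take a conjugacy class in $Z\setminus Z_\infty$ that avoids this finite set, and $y\in\tilde M$ with $\G_y$ in that class. Let $s$ be $1$ at $y$ and $0$ on the rest of $\tilde M$, and put $x=(\tilde Es)[y]$. Then $\Theta(\g x)=s(\g y)$ for all $\g$, so $\Stab(x)=\G_y$. The orbit of $(\G_y,x)$ lies in $O$, which proves the claim.

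Over each conjugacy class in $Z\setminus Z_\infty$ there are finitely many exact orbits, and there is at least one, that of $(H,1_H)$. Fix a metric and choose an exact orbit whose largest distance from $X_\infty$ is least. By the claim, the chosen orbits accumulate only on $X_\infty$. Their union with $X_\infty$ is therefore a proper set. An invariant measure on $Z$ splits into a part on $Z_\infty$ and parts on the countably many finite classes, and each part lifts uniquely.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t3}]
Starting from the register $(Y,3)$, apply Lemma \ref{separate} with $L=Y$ to the elements of $\G$ in turn, and compose. Lemma \ref{limit} gives the first assertion.

Now let $\G=\bigoplus_{n\geq0}\mathbb Z/2\mathbb Z$ and $K_n=\{\g:\g_n=0\}$. Then $K_n\to\G$, so
$$Z=\{K_0\}\cup\{K_0\cap K_n:n\geq1\}$$
is closed and invariant. Suppose that a binary subshift has, for each $n\geq1$, a point $x_n$ with stabilizer $K_0\cap K_n$. As a function of $(\g_0,\g_n)$, the point $x_n$ is the indicator of a subset of $(\mathbb Z/2\mathbb Z)^2$ that no nonzero translation preserves. Such a subset has one or three elements. So some translate of $x_n$ is constant on $K_n$. A limit point of these translates is constant, and its stabilizer $\G$ is not in $Z$. Hence $Z$ is not the set of stabilizers of any binary subshift.

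Finally, let $Z=\{\G\}\cup\{K_n:n\geq0\}$, and let $X$ be a $Z$-proper subshift over a finite alphabet. A point $x_n\in X$ with stabilizer $K_n$ takes two different values on the two cosets of $K_n$. Along a subsequence these are fixed letters $a$ and $b$. Then $x_n$ and its other translate converge to the constants $a$ and $b$. So the point mass at $\G$ has two lifts.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t4}]
Let $Y=Y_{\Sub(\G)}$. A Borel graph of degree at most $d$ has a proper Borel coloring with $d+1$ colors \cite{KST}. Coloring the $F_n$-graphs of the given action, we get an equivariant Borel map to $Y$ that preserves stabilizers. So it suffices to consider $Y$ itself.

Let $E_0$ be a monotone code from $(M_0,3)$ to $(Y,k)$. We construct a Borel filling $f$ of $(Y,k)$ with $\Stab(f[y])=\G_y$ for all $y\in\G M_0$. List the pairs $(g,\g M_0)$, where $g,\g\in\G$, as a sequence $(g_n,L_n)$. Lemma \ref{separate} gives monotone codes $E_n$ from $(M_n,3)$ to $(M_{n-1},3)$ that separate $g_n$ on $L_n$, with $\G M_n=\G M_0$. Let $f_n$ be the image of the zero filling under $E_0E_1\cdots E_n$. By monotonicity $f_n\leq f_{n+1}$, so these continuous functions converge pointwise to a Borel function $f$. For fixed $y$ and $n$, the names $(E_0\cdots E_ns)[y]$ form a compact set. It contains $f_m[y]$ for all $m\geq n$, and hence it contains $f[y]$. Thus $g_nf[y]\neq f[y]$ whenever $y\in L_n$ and $g_ny\neq y$, as required.

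For three symbols, take $E_0$ to be the identity of $(Y,3)$. For two symbols, Lemma \ref{binary} gives a binary $f$ that works on the invariant open set $\G O_{S,R}$. These countably many sets cover all infinite orbits. Enumerate them, and on each infinite orbit use the function attached to the first set that contains it.
\end{proof}

\end{document}
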